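\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\newtheorem{lemma}[definition]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Sph}{\widehat{\mathbb{C}}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\eps}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Capa}{\operatorname{Cap}}
\newcommand{\Cdim}{\operatorname{Cdim}_A}

\title[QS Embeddings into the Plane]{Quasisymmetric Embeddings of Metric Spaces into the Plane}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
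We characterize the bounded metric spaces that embed quasisymmetrically into the plane. They are exactly the spaces that are doubling, are linearly planar, and have bounded transboundary capacity. The second condition is a quantitative form of topological planarity. The third bounds a discrete version of Schramm's transboundary modulus. No connectivity or measure is assumed, and the holes of the space may have any shape, so the theorem applies to every metric Sierpi\'nski carpet. We deduce that for spaces of conformal Assouad dimension less than two the only obstruction is the topological one. We also show that every compact Loewner space homeomorphic to a planar set embeds quasisymmetrically into the plane, which settles the borderline case of $2$-Loewner carpets.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Quasisymmetric planarity of metric spaces}
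Call a metric space \emph{QS planar} if it has a quasisymmetric embedding into $\C$. Much of the interest in this property comes from the conjectures of Cannon and of Kapovich and Kleiner on boundaries of hyperbolic groups. For a carpet boundary, the theorem of Bonk \cite{Bonk} reduces the latter conjecture to QS planarity. A proof of Cannon's conjecture was recently announced in \cite{OpenAI}; we do not use it.

For spaces without a group action, criteria are known in several special classes. Bonk and Kleiner \cite[Theorem 11.1]{BK} characterized the quasisymmetric images of the round sphere by a bound on combinatorial modulus. Merenkov and Wildrick \cite{MW} gave sufficient conditions for Ahlfors $2$-regular surfaces homeomorphic to planar domains, and asked for a criterion that is quasisymmetrically invariant. Ha\"issinsky \cite{Hai} embedded the carpet boundaries of conformal dimension less than two. Hakobyan and Li \cite{HL} solved the problem for the dyadic slit carpets $\mathcal S_{\mathbf r}$: such a carpet is QS planar exactly when $\mathbf r\in\ell^2$, and exactly when it has their transboundary Loewner property. Hakobyan and Rehmert \cite{HR} then used a version of that property to characterize, within a large class of metric surfaces, those quasisymmetric to circle domains with uniformly relatively separated boundary components.

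Each of these results concerns a surface or a carpet whose holes are given in advance and are well shaped. Here we characterize QS planarity among all bounded metric spaces. Two definitions are needed.

\subsection{Linear planarity}
The first condition asks for a planar drawing that records which subsets are far apart relative to their size. It places no restriction on sizes or shapes in the drawing.

\begin{definition}\label{def:hull}
Let $F$ be a finite metric space and $\lambda\ge1$. A \emph{$\lambda$-hull system} on $F$ assigns to each nonempty $A\subset F$ a continuum $K(A)\subset\C$ with connected complement, so that
\begin{itemize}
\item[(H1)] $K(A)\subset K(A')$ if $A\subset A'$;
\item[(H2)] $K(A)\cap K(A')=\emptyset$ if $\dist(A,A')>\lambda\max\{\diam A,\diam A'\}$.
\end{itemize}
A metric space is \emph{linearly planar} if, for some $\lambda$, each of its finite subsets has a $\lambda$-hull system.
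\end{definition}

The model is the convex hull in $\C$. The condition is quasisymmetrically invariant. For linearly locally connected (LLC) continua it follows from topological planarity, see Proposition \ref{prop:continua}.

\subsection{Transboundary capacity}
Schramm's transboundary modulus \cite{Schramm} adds to the usual area term one weight for each hole of a planar domain. An abstract space has no complement, so we first locate its holes from within. Let $\DD$ be the closed unit disk.

\begin{definition}\label{def:interior}
A point $x\in X$ is \emph{$(r,\eps)$-interior} if there are a map $g:\DD\to X$, not necessarily continuous, and a number $\tau>0$ such that $g(0)=x$ and
\[
d(g(z),g(w))\ge r\ \text{ if } |z-w|\ge1,\qquad d(g(z),g(w))\le\eps r\ \text{ if }|z-w|<\tau .
\]
\end{definition}

In other words, $x$ is the center of a disk of size at least $r$, seen at resolution $\eps r$.

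Let $X$ be bounded and doubling. Fix maximal $2^{-k}$-separated sets $X_k\subset X$, $k\in\mathbb Z$, with $X_k\subset X_{k+1}$. The \emph{balls of generation $k$} are the balls $B(z,2^{1-k})$, $z\in X_k$. Such a ball is an \emph{$\eps$-hole ball} if its diameter is at least $\eps2^{-k}$ and it contains a point that is not $(2^{-k},\eps)$-interior. For $j\le n$, let $\calB(\eps;j,n)$ consist of all balls of generation $n$ and all $\eps$-hole balls of generations $j,\dots,n-1$. Balls are indexed by center and generation.

\begin{definition}\label{def:cap}
For $x\in X$ and $j\le n$ let
\[
\Capa_\eps(x;j,n)=\inf_u\sum_{B\in\calB(\eps;j,n)}(\osc_Bu)^2,
\]
where $u:X\to[0,1]$ equals $1$ on $B(x,2^{-j})$ and $0$ outside $B(x,2^{1-j})$. The space $X$ has \emph{bounded transboundary capacity} if $\sup_{x,j,n}\Capa_\eps(x;j,n)<\infty$ for every $\eps\in(0,1)$.
\end{definition}

The balls of generation $n$ play the role of the Dirichlet integral, and the hole balls play the role of Schramm's weights. We can now state our main result.

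\begin{theorem}\label{thm:main}
A bounded metric space is QS planar if and only if it is doubling, is linearly planar, and has bounded transboundary capacity.
\end{theorem}

The theorem holds for any choice of the sets $X_k$, and it is quantitative. The distortion of the embedding depends only on the doubling constant, on $\lambda$, and on the capacity bound for one value of $\eps$ determined by those two constants. Conversely, all these constants are controlled by the distortion of any embedding. An unbounded space is therefore QS planar if and only if its balls satisfy the three conditions uniformly.

\subsection{Carpets and continua}
Let $Y$ be a compact metric space, embedded topologically in $\Sph$. We say that the embedding has \emph{no necks} if there is $C>1$ such that, for all $y\in Y$ and $r>0$, the set $Y\setminus B(y,Cr)$ lies in one component of $\Sph\setminus\overline B(y,r)$. Here the balls are those of $Y$.

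\begin{corollary}\label{cor:continua}
\begin{enumerate}
\item Let $X$ be an LLC metric carpet or, more generally, an LLC continuum homeomorphic to a subset of $\C$, or a proper closed subset of an LLC metric $2$-sphere. Then $X$ is QS planar if and only if it is doubling and has bounded transboundary capacity.
\item A continuum of bounded turning is QS planar if and only if it is doubling, has bounded transboundary capacity, and has a topological embedding into $\C$ with no necks.
\end{enumerate}
\end{corollary}

The slit carpets $\mathcal S_{\mathbf r}$ are doubling and lie in LLC spheres \cite{HL}. Those with $\mathbf r\notin\ell^2$ thus show that the capacity condition does not follow from the other two.

\subsection{Quasisymmetric embeddings and conformal dimension}
Let $\Cdim X$ be the infimum of the Assouad dimensions of the spaces quasisymmetric to $X$. Below dimension two the capacity condition is automatic.

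\begin{theorem}\label{thm:dim}
Let $X$ be a bounded metric space.
\begin{enumerate}
\item If $\Cdim X<2$, then $X$ is QS planar if and only if it is linearly planar.
\item If $X$ has Nagata dimension at most $1$, then $X$ is QS planar if and only if it is linearly planar and $\Cdim X<2$.
\end{enumerate}
\end{theorem}

For example, every closed subset $X$ of an LLC metric $2$-sphere with $\Cdim X<2$ is QS planar. The sphere need not be doubling, and $X$ need not be connected. This extends the embedding theorem of Ha\"issinsky mentioned above.

\subsection{Quasisymmetric embeddings and Loewner spaces}
Cheeger and Eriksson-Bique \cite{CE} proved that planar $Q$-Loewner spaces are QS planar when $1<Q<2$. Hakobyan and Li \cite{HL} singled out the case $Q=2$ as unresolved, and settled it for dyadic slit carpets. We settle it in general.

\begin{theorem}\label{thm:loewner}
Let $X$ be a compact, Ahlfors $Q$-regular, $Q$-Loewner space, $Q>1$, that is homeomorphic to a subset of $\C$. Then $X$ is QS planar, and $Q\le2$. In particular, every $2$-Loewner carpet is QS planar.
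\end{theorem}

\subsection{Method and scope}
We triangulate, uniformize, and estimate moduli, following the scheme of Bonk and Kleiner \cite{BK}, which in turn builds on Cannon's work \cite{Cannon}. Sums of oscillations over balls of all scales are familiar from hyperbolic fillings \cite{BS}. The earlier works obtain a sphere by gluing disks into given peripheral circles. That is impossible here, since there may be no circles at all. Instead we build a triangulated sphere of bounded degree directly from a hull system. Its triangles occur only at the finest scale and at hole balls, which is why the capacity condition controls its conformal structure.

Our criterion is an upper bound, whereas the transboundary Loewner property is a lower bound. We do not address the conjectures of \cite{HL} on that property in their literal form.

\subsection{Outline of the paper}
Section \ref{sec:background} collects standard facts. Section \ref{sec:planar} gives examples of linearly planar spaces, and Section \ref{sec:necessity} bounds the capacity of QS planar spaces. The triangulated spheres are built in Section \ref{sec:spheres}, and Section \ref{sec:embedding} shows when they produce an embedding. Section \ref{sec:proof} proves Theorems \ref{thm:main} and \ref{thm:dim} and Corollary \ref{cor:continua}. Section \ref{sec:loewner} proves Theorem \ref{thm:loewner}.

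\section{Background}\label{sec:background}

\subsection{Notations and Definitions}
We write $B(x,r)$ and $\overline B(x,r)$ for open and closed balls, and $\osc_Bu=\sup_Bu-\inf_Bu$. A continuum is a nonempty compact connected set. We assume throughout that $X$ has at least two points.

A space is \emph{doubling} if each ball is covered by boundedly many balls of half the radius. A ball of radius $t2^{-k}$ then contains at most $C(t)$ points of $X_k$. The \emph{Assouad dimension} is the infimum of the $Q$ such that every set of diameter $R$ is covered by at most $C(R/r)^Q$ sets of diameter at most $r$, for all $r\le R$. The \emph{Nagata dimension} is at most $1$ if for every $s>0$ there is a cover by sets of diameter at most $Cs$ such that each set of diameter at most $s$ meets at most two of them.

A space has \emph{bounded turning} if any two points $x,y$ lie in a continuum of diameter at most $Cd(x,y)$. It is \emph{LLC} if, in addition, any two points outside a ball $B(z,Cr)$ lie in a continuum that avoids $B(z,r)$.

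\subsection{Quasisymmetric mappings}
An embedding $f$ is \emph{$\eta$-quasisymmetric}, for a homeomorphism $\eta$ of $[0,\infty)$, if $d(x,y)\le t\,d(x,z)$ implies $d(f(x),f(y))\le\eta(t)\,d(f(x),f(z))$. Inverses of such maps are quasisymmetric, the maps extend to completions, and they preserve the doubling property, all quantitatively. For bounded sets $A\subset A'$ with $\diam A>0$,
\begin{equation}\label{eq:diam}
\diam f(A')\le 2\eta\Big(\frac{\diam A'}{\diam A}\Big)\diam f(A).
\end{equation}
See \cite[Chapter 10]{Hei}.

\subsection{Classical Modulus}
If a ring domain $A$ in a Riemann surface is conformally equivalent to $\{1<|z|<e^\mu\}$, we write $\mu(A)=\mu$. We use the following facts from \cite[Chapter 4]{Ahl}.
\begin{itemize}
\item[(M1)] The curves joining the two boundary components have modulus $2\pi/\mu(A)$. This number is at most the Dirichlet integral of any Lipschitz function equal to $0$ on one component and $1$ on the other. The circles $\{|z|=t\}$, $1<t<e^\mu$, have modulus $\mu/2\pi$.
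\item[(M2)] If $A$ contains disjoint rings $A_i$ that separate its boundary components, then $\mu(A)\ge\sum\mu(A_i)$.
\item[(M3)] If $A\subset\C$ separates $\{0,w\}$ from $\{w',\infty\}$, then $\mu(A)\le\log\big(16(1+|w'|/|w|)\big)$.
\end{itemize}

\subsection{Plane topology}
Let $K\subset\C$ be compact. By classical theorems of Borsuk and Eilenberg \cite[Chapter IV]{Bur}, $z-p$ has a continuous logarithm on $K$ when $p$ lies in the unbounded component of $\C\setminus K$. If instead $p_1,\dots,p_q$ lie in distinct bounded components, and $\prod(z-p_l)^{n_l}$ has a continuous logarithm on $K$ for some integers $n_l$, then all $n_l$ vanish.

\begin{lemma}\label{lem:count}
Let $K_1,\dots,K_N\subset\Sph$ be continua with union $K$, and let $S\subset\Sph\setminus K$. Suppose that $S$ lies in one component of $\Sph\setminus(K_i\cup K_j)$ whenever $K_i\cap K_j\ne\emptyset$, including when $i=j$. Then $S$ meets at most $N^2+1$ components of $\Sph\setminus K$.
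\end{lemma}

\begin{proof}
Let $p_0,\dots,p_q\in S$ lie in distinct components. We may assume $p_0=\infty$. For $l\ge1$ choose a continuous logarithm $L_{l,i}$ of $z-p_l$ on each $K_i$. If $K_i$ meets $K_j$, there is also a logarithm on $K_i\cup K_j$. As $K_i$ and $K_j$ are connected, $L_{l,i}-L_{l,j}$ is then equal to a single constant in $2\pi\sqrt{-1}\,\mathbb Z$ on all of $K_i\cap K_j$. If $q>N^2$, there are integers $n_l$, not all zero, for which the functions $\sum_l n_lL_{l,i}$ agree on all overlaps. They define a logarithm of $\prod(z-p_l)^{n_l}$ on $K$, which is impossible.
\end{proof}

The next lemma is the usual Borsuk--Ulam proof of invariance of domain.

\begin{lemma}\label{lem:BU}
Let $G:\DD\to\C$ be continuous, with $G(z)\ne G(w)$ whenever $|z-w|=1$. Then $G(\DD)$ contains every connected set that contains $G(0)$ and avoids $G(\partial\DD)$.
\end{lemma}

\begin{proof}
For $0\le t\le1$, the loops $z\mapsto G(\frac z{1+t})-G(\frac{-tz}{1+t})$, $|z|=1$, avoid $0$. The last of them is an odd map. Hence $G|_{\partial\DD}$ has odd winding number about $G(0)$, and so about every point of the given set.
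\end{proof}

\section{Linearly Planar Spaces}\label{sec:planar}

\begin{lemma}\label{lem:invariant}
Linear planarity is quasisymmetrically invariant, and every QS planar space is linearly planar.
\end{lemma}

\begin{proof}
Let $f$ be $\eta$-quasisymmetric, and let $A,A'$ be finite sets as in (H2). For $a\in A$ and $a'\in A'$ we have $\diam f(A)\le2\eta(1/\lambda)\,d(f(a),f(a'))$, and likewise for $f(A')$. So for large $\lambda$ any given hull system on the image pulls back to a $\lambda$-hull system. Convex hulls form a $2$-hull system on each finite subset of $\C$.
\end{proof}

\begin{proposition}\label{prop:continua}
Let $Y$ be a continuum of bounded turning, embedded in $\Sph$ with no necks. Then every closed set $X\subset Y$ with $X\ne\Sph$ is linearly planar. If $Y$ is LLC, every topological embedding of $Y$ into $\Sph$ has no necks.
\end{proposition}

\begin{proof}
The last claim is immediate from the definition of LLC. Let $C>1$ be a constant for both hypotheses on $Y$.

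We first place the point $\infty$. If $Y=\Sph$, put $\infty$ in $Y\setminus X$ and let $d_0=\dist(\infty,X)$. Otherwise put $\infty$ outside $Y$. Choose distinct $y_0,y_1\in Y$ that can be reached from $\infty$ by arcs meeting $Y$ only at their endpoints, and let $d_0=d(y_0,y_1)/2$. In both cases, if $a\in X$ and $Cr<d_0$, then $Y\setminus B(a,Cr)$ lies in the component of $\Sph\setminus\overline B(a,r)$ that contains $\infty$.

Let $F\subset X$ be finite. Join each pair $a,b\in F$ by a continuum $\gamma_{ab}\subset Y$ of diameter at most $Cd(a,b)$, and put $\Gamma(A)=\bigcup_{a,b\in A}\gamma_{ab}$. Then $\Gamma(A)\subset\overline B(a,2C\diam A)$ for each $a\in A$. If $2C^2\diam A<d_0$, let $K(A)$ be the union of $\Gamma(A)$ and its bounded complementary components. For all other $A$, let $K(A)$ be one fixed closed disk containing the sets just defined. Then (H1) holds.

Take $\lambda>2C^2+2C+2C^2\diam Y/d_0$. Let $A,A'$ be as in (H2), and let $t$ be the larger of their diameters. The case $t=0$ is trivial. Otherwise $2C^2t<d_0$, and $\Gamma(A')$ avoids $B(a,2C^2t)$ for $a\in A$. So $\Gamma(A')$ lies in the unbounded component of the complement of $\Gamma(A)$, and vice versa. Hence $K(A)\cap K(A')=\emptyset$.
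\end{proof}

\section{QS planarity implies bounded capacity}\label{sec:necessity}

In this section $X$ is bounded and doubling, and $f$ is an $\eta$-quasisymmetric embedding of $X$ into a metric space. Fix $\eps$, $x$ and $j\le n$. Constants depend only on $\eps$, $\eta$ and the doubling constant. Put
\[
Z=B(x,6\cdot2^{-j}),\qquad R=\diam f(Z),\qquad s_B=\diam f(B).
\]
Let $\calB$ be the family of the balls $B\in\calB(\eps;j,n)$ with $B\subset Z$ and $s_B>0$. It contains two \emph{kinds} of balls: those of generation $n$, and hole balls of earlier generations.

If $u$ is admissible in Definition \ref{def:cap}, then every ball of $\calB(\eps;j,n)$ on which $u$ is nonconstant meets $B(x,2^{1-j})$, and so lies in $Z$. If $R=0$, the capacity is therefore zero. Assume $R>0$.

\begin{lemma}\label{lem:test}
$\Capa_\eps(x;j,n)\le CR^{-2}\sum_{B\in\calB}s_B^2$.
\end{lemma}

\begin{proof}
Let $E=B(x,2^{-j})$. If $a\in E$ and $b\notin B(x,2^{1-j})$, then $d(a,z)\le7d(a,b)$ for all $z\in Z$. Thus $R\le2\eta(7)\,d(f(a),f(b))$. The function
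\[
u(y)=\max\{0,\,1-2\eta(7)\dist(f(y),f(E))/R\}
\]
is therefore admissible, and $\osc_Bu\le2\eta(7)s_B/R$.
\end{proof}

\begin{lemma}\label{lem:overlap}
For $B\in\calB$ and $t\ge1$, at most $C(t)$ balls $B'\in\calB$ of the same kind as $B$ satisfy $s_B/t\le s_{B'}\le ts_B$ and $\dist(f(B),f(B'))\le ts_B$.
\end{lemma}

\begin{proof}
By \eqref{eq:diam} for $f^{-1}$, we have $\diam(B\cup B')\le C(t)\min\{\diam B,\diam B'\}$. A hole ball of generation $k$ has diameter between $\eps2^{-k}$ and $4\cdot2^{-k}$. So for either kind the generations of $B$ and $B'$ differ by a bounded amount, and the distance between the centers is a bounded multiple of the radius of $B$. The claim follows from doubling.
\end{proof}

\begin{lemma}\label{lem:hole}
Suppose $f(X)\subset\C$. There are constants $A,A'$ such that for every hole ball $B\in\calB$ some $w_B\in\C$ satisfies
\[
\dist(w_B,f(B))\le As_B,\qquad \dist(w_B,f(X))\ge s_B/A'.
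\]
\end{lemma}

\begin{proof}
Let $B$ have generation $k$, and put $r=2^{-k}$ and $s=s_B$. Let $y\in B$ be a point that is not $(r,\eps)$-interior. We choose $A\ge1$, and then $A'\ge4$, so that for all $a,b\in X$ with $|f(a)-f(y)|\le2As$,
\begin{align}
d(a,b)<r&\ \Longrightarrow\ |f(a)-f(b)|<As/2,\label{eq:h1}\\
d(a,b)>\eps r&\ \Longrightarrow\ |f(a)-f(b)|>3s/A'.\label{eq:h2}
\end{align}
For \eqref{eq:h1}, fix $t$ with $\eta(1/t)<1/4$. If $d(a,y)>tr$, then $|f(a)-f(b)|\le\eta(1/t)\,2As<As/2$. Otherwise $\diam(B\cup\{a,b\})\le C\diam B$, and \eqref{eq:diam} gives $|f(a)-f(b)|\le Cs$ with $C$ independent of $A$. So \eqref{eq:h1} holds for large $A$.

For \eqref{eq:h2}, inequality \eqref{eq:diam} for $f^{-1}$ gives $\diam(B\cup\{a\})\le C(A)r$. Hence $s\le2\eta(C(A)/\eps)|f(a)-f(b)|$, and \eqref{eq:h2} holds for large $A'$.

Suppose that no point of the disk $f(y)+As\DD$ can serve as $w_B$. Then there is $g:\DD\to X$ with $g(0)=y$ and $|f(g(z))-f(y)-Asz|<s/A'$ for all $z$. By \eqref{eq:h1} and \eqref{eq:h2}, this map satisfies Definition \ref{def:interior} with $\tau=1/(AA')$. This contradicts the choice of $y$.
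\end{proof}

\begin{proposition}\label{prop:necessity}
If $f(X)\subset\C$, or if $f(X)$ has Assouad dimension less than $2$, then $X$ has bounded transboundary capacity.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:test} it suffices to show that $\sum_{\calB}s_B^2\le CR^2$.

Suppose $f(X)\subset\C$. To a ball $B=B(z,2^{1-n})$ of generation $n$ assign the open disk with center $f(z)$ and radius $s_B/(4\eta(2))$. These disks are disjoint, because $s_B\le2\eta(2)|f(z)-f(z')|$ for every other $z'\in X_n$. To a hole ball of earlier generation assign the disk with center $w_B$ and radius $s_B/(2A')$. Every point $p$ of this disk satisfies
\[
s_B/(2A')\le\dist(p,f(X))\le\dist(p,f(B))\le2As_B .
\]
By Lemma \ref{lem:overlap}, these disks have bounded overlap. All the disks lie within $CR$ of $f(x)$, so comparing areas gives the bound.

Suppose now that $f(X)$ has Assouad dimension less than $Q<2$. For each $i\ge0$, cover $f(Z)$ by $C2^{iQ}$ sets of diameter at most $2^{-i}R$, where $C$ now also depends on $f(X)$ and $Q$. By Lemma \ref{lem:overlap}, at most $C2^{iQ}$ balls satisfy $2^{-i-1}R<s_B\le2^{-i}R$. Summing over $i$ gives the bound.
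\end{proof}

\section{Triangulated Spheres}\label{sec:spheres}

From now on $X$ is bounded, doubling and linearly planar with constant $\lambda$. After scaling by a power of $2$ we assume $\diam X<1$. Fix a large integer $m$ and a $\lambda$-hull system on the finite set $X_m$. No constant below depends on $m$. In this section constants depend only on $\lambda$ and the doubling constant.

\subsection{Disks}
Put $\Lambda=4\lambda+4$. For each $x\in X_m$ choose a point $p_x\in K(\{x\})$. For $x\in X_m$ and $|k|\le m$, choose a closed Jordan domain $D(x,k)\subset\C$ with
\[
K\big(X_m\cap B(x,2^{1-k})\big)\subset\inte D(x,k).
\]
A continuum with connected complement has arbitrarily small neighborhoods of this type. So by (H1) and (H2) we can choose the domains, in order of increasing $k$, such that
\begin{itemize}
\item[(D1)] $D(y,j)\subset\inte D(x,k)$ if $j>k$ and $d(x,y)\le2^{-k}$;
\item[(D2)] $d(x,y)\le\Lambda2^{-k}$ if $j\ge k$ and $D(x,k)\cap D(y,j)\ne\emptyset$.
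\end{itemize}
For $k<-m$ put $D(x,k)=\Sph$. Both properties remain true. Let
\[
U_k=\bigcup_{x\in X_k}D(x,k)\quad(k\le m),\qquad U_k=\emptyset\quad(k>m).
\]
By (D1), $D(y,k)\subset\inte U_{k-1}$ for all $y\in X_m$ and $k\le m$. In particular $U_k\subset\inte U_{k-1}$.

A pair $(x,k)$, with $-m-1\le k\le m$ and $x\in X_k$, is \emph{exposed} if the set
\[
S(x,k)=D(x,k)\setminus U_{k+1}
\]
is nonempty. The sets $S(x,k)$ cover $\Sph$. The next lemma shows that, above the finest scales, exposed pairs occur only at holes of $X$.

\begin{lemma}\label{lem:exposed}
Let $2^c\ge\Lambda+1$ and $\eps\le2^{-c-3}$. If $(y,k)$ is exposed and $-m\le k\le m-4$, then $y$ is not $(2^{c-k},\eps)$-interior.
\end{lemma}

\begin{proof}
Suppose that $g$ and $\tau$ are as in Definition \ref{def:interior}. Triangulate $\DD$ with mesh less than $\tau$ and with $0$ as a vertex. For each vertex $v$ choose $y_v\in X_m$ within $2^{-m}$ of $g(v)$, with $y_0=y$. If $v$ is a vertex of a triangle $\sigma$, then $d(g(z),y_v)<2^{-k-2}$ for all $z\in\sigma$, and $d(y_v,y_{v'})\le2^{-k-2}$ for the other vertices $v'$ of $\sigma$.

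Define $G:\DD\to\C$ as follows. Put $G(v)=p_{y_v}$. Map each edge $vv'$ to a path so close to the continuum $K(\{y_v,y_{v'}\})$ that it lies in $\inte D(y_w,k+2)$ for every vertex $w$ of every triangle containing that edge. For each triangle $\sigma$ choose a vertex $w(\sigma)$, and extend $G$ over $\sigma$ with values in $D(y_{w(\sigma)},k+2)$. Then $G(\DD)\subset U_{k+1}$.

If $z\in\sigma$, $z'\in\sigma'$ and $|z-z'|=1$, then
\[
d(y_{w(\sigma)},y_{w(\sigma')})\ge2^{c-k}-2^{-k-1}>\Lambda2^{-k}.
\]
So $G(z)\ne G(z')$ by (D2). In the same way, $G(\partial\DD)$ avoids $D(y,k)$, which contains $G(0)$. Lemma \ref{lem:BU} gives $D(y,k)\subset U_{k+1}$, a contradiction.
\end{proof}

\subsection{A cover by connected sets}
Fix an integer $a_0$ with $2^{a_0}\ge4\Lambda$. For an exposed pair put
\[
\Omega(x,k)=\inte D(x,k-a_0)\setminus U_{k+a_0}.
\]
This open set contains $S(x,k)$. It may have very many components, but few of them matter.

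\begin{lemma}\label{lem:components}
The set $S(x,k)$ meets at most $C$ components of $\Omega(x,k)$.
\end{lemma}

\begin{proof}
If $k+a_0>m$, then $\Omega(x,k)$ is connected. Otherwise it is the complement of the union of the following continua: the set $K_0=\Sph\setminus\inte D(x,k-a_0)$, omitted if empty, and the disks $K_i=D(y_i,k+a_0)$, $y_i\in X_{k+a_0}$, that meet $D(x,k-a_0)$. Their number is bounded, by (D2) and doubling. We check the hypothesis of Lemma \ref{lem:count}.

Suppose $K_i$ meets $K_j$, with $i,j\ge1$. By (D2) and (D1), $K_i\cup K_j\subset D(y_i,k+2)\subset U_{k+1}$. The complement of $D(y_i,k+2)$ is connected and contains $S(x,k)$.

Suppose $K_0$ meets $K_j$, with $j\ge1$. Then $d(x,y_j)>2^{a_0-k}$ by (D1), so $K_j$ avoids $D(x,k)$ by (D2). The set $K_0$ also avoids $D(x,k)$, which is connected and contains $S(x,k)$. This also covers the pair $K_0,K_0$.
\end{proof}

\subsection{The triangulation}
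For a triangle $T$ of a triangulation, let $N(T)$ be the union of the triangles that meet $T$. All triangles are closed.

\begin{proposition}\label{prop:triangulation}
There are constants $a,C$ and a simplicial triangulation of $\Sph$, in which each triangle $T$ is labeled by an exposed pair $(x_T,k_T)$, such that
\begin{itemize}
\item[(T1)] each vertex has degree at most $C$, and each label is used at most $C$ times;
\item[(T2)] $N(T)\subset D(x_T,k_T-a)\setminus U_{k_T+a}$ for every $T$.
\end{itemize}
\end{proposition}

\begin{proof}
\emph{Step 1: the cover.} For each exposed pair $(x,k)$, take the components of $\Omega(x,k)$ that meet $S(x,k)$, and label them by $(x,k)$. They form a finite cover $\mathcal W$ of $\Sph$ by connected open sets, and each label is used boundedly often.

Suppose that two members intersect, and that their labels are $(x,k)$ and $(x',k')$. The first lies in $U_{k-a_0-1}$ and the second avoids $U_{k'+a_0}$. By symmetry $|k-k'|\le2a_0$, and by (D2), $d(x,x')\le C2^{-k}$. Hence the intersection graph of $\mathcal W$ has bounded degree. Color it with a bounded number $M$ of colors, so that members of the same color are disjoint.

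\emph{Step 2: a partition into connected pieces.} Choose continua $E_W\subset W$, $W\in\mathcal W$, that still cover $\Sph$. Tile $\Sph$ by the dual cells of a triangulation so fine that every tile meeting $E_W$ lies in $W$. Let $W^*$ be the union of the tiles meeting $E_W$. It is connected. Note that tiles that meet share an edge, and that at most three tiles meet at a point.

We assign the tiles to \emph{pieces} in $M$ stages. At stage $i$ we treat the sets $W$ of color $i$. If no tile of $W^*$ has been assigned, then $W^*$ becomes a new piece, with \emph{root} $W$. Otherwise we assign the remaining tiles of $W^*$ one at a time, each to the piece of an adjacent tile of $W^*$ that is already assigned.

Pieces remain connected. By induction, after stage $i$ each assigned tile lies in a member of $\mathcal W$ at graph distance less than $i$ from the root of its piece. At the end all tiles are assigned. The roots of two pieces that touch are at graph distance at most $2M$, so each piece touches boundedly many others. Label each piece by the label $(x,k)$ of its root. By Step 1 and (D1), there is a constant $a$ such that the piece and all pieces touching it lie in $D(x,k-a)\setminus U_{k+a}$.

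\emph{Step 3: each piece has bounded complexity.} A piece $P$ is a compact planar surface with connected interior. Each component of $\Sph\setminus P$ contains the interior of a piece touching $P$, so $P$ has boundedly many boundary circles. Three given pieces have at most two common points. Otherwise, joining an interior point of each piece to three common points would embed the graph $K_{3,3}$ in the sphere. Hence $\partial P$ contains boundedly many \emph{triple points}, where three pieces meet.

Mark all triple points. Mark two more points on each boundary arc between consecutive triple points, and three points on each boundary circle without triple points. The marked pieces belong to a bounded number of homeomorphism types. So each can be triangulated by boundedly many triangles, with the marked points as its boundary vertices. These triangulations fit together, and after two barycentric subdivisions the result is simplicial. Give each triangle the label of its piece. A vertex lies in at most three pieces, so (T1) holds, and (T2) follows from Step 2.
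\end{proof}

\begin{lemma}\label{lem:T}
There is a constant $a'$ such that, for $y\in X_m$ and $k\le m$:
\begin{itemize}
\item[(T3)] if $N(T)$ meets $D(y,k)$, then $k_T\ge k-a$, $d(x_T,y)\le\Lambda2^{2a-k}$, and $N(T)\subset\inte D(y,k-a')$;
\item[(T4)] if $j\ge0$, at most $C(j)$ triangles meet $D(y,k)\setminus U_{k+j}$, and each has $k_T\le k+j+a$;
\item[(T5)] if $T$ meets $T'$, then $|k_T-k_{T'}|\le2a$ and $d(x_T,x_{T'})\le\Lambda2^{3a-k_T}$.
\end{itemize}
\end{lemma}

\begin{proof}
In (T3), $N(T)$ meets $U_{k-1}$ and avoids $U_{k_T+a}$, so $k_T\ge k-a$. The other claims follow from (T2), (D2) and (D1). In (T4), the triangle lies in $U_{k_T-a-1}$ but not in $U_{k+j}$, which gives the bound on $k_T$. The count follows from (T3), (T1) and doubling. For (T5), apply (T3) with the disk $D(x_{T'},k_{T'}-a)$, and then exchange $T$ and $T'$.
\end{proof}

\subsection{The conformal structure}
Make each triangle equilateral with side $1$, and call the resulting polyhedral sphere $\Sigma_m$. \emph{From now on, lengths, areas, Dirichlet integrals and moduli refer to $\Sigma_m$.} By the uniformization theorem there is a conformal homeomorphism $\varphi$ from $\Sigma_m$ onto the Riemann sphere with $\varphi(\infty)=\infty$.

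Barycentric coordinates on $\Sigma_m$ are $(2/\sqrt3)$-Lipschitz, and at each point one of them is at least $1/3$. Hence a curve of length less than $1/4$ lies in the open star of a vertex, which is an open disk.

\section{Embeddings into the Plane}\label{sec:embedding}

For an integer $b\ge1$ consider the rings
\[
A(x,k)=\inte D(x,k)\setminus D(x,k+b)\subset\Sigma_m .
\]

\begin{proposition}\label{prop:ring}
Suppose there are $b$ and $\mu_0>0$ such that, for all large $m$,
\begin{equation}\label{eq:ring}
\mu(A(x,k))\ge\mu_0\qquad\text{for all }x\in X_m\text{ and }|k|\le m/2 .
\end{equation}
Then $X$ is QS planar. The distortion depends only on $\lambda$, $b$, $\mu_0$ and the doubling constant.
\end{proposition}

\begin{proof}
Put $f_m(x)=\varphi(p_x)$. For a fixed $x\in X_m$ let
\[
L_k=\max_{p\in D(x,k)}|\varphi(p)-f_m(x)|,\qquad l_k=\min_{p\in\partial D(x,k)}|\varphi(p)-f_m(x)| .
\]
Then $l_k\le L_k$, and both decrease as $k$ increases. We take $m$ large, so that \eqref{eq:ring} applies to all the rings used below.

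\emph{Step 1: there is a constant $s$ with $L_{k+s}\le l_k/2$ for $|k|\le m/3$.} By (M2), the ring $\inte D(x,k)\setminus D(x,k+ib)$ has $\mu\ge i\mu_0$. By (M3), $i\mu_0\le\log(16(1+l_k/L_{k+ib}))$. Take $s=ib$ with $i$ large.

\emph{Step 2: $l_{k-s-1}\le CL_k$ for $|k|\le m/4$.} Assume $l_{k-s-1}>L_k$. Let $\Gamma$ consist of the preimages under $\varphi$ of the circles about $f_m(x)$ with radii strictly between these two numbers. Its modulus is $\frac1{2\pi}\log(l_{k-s-1}/L_k)$, and we bound this from above. Each $\gamma\in\Gamma$ is a Jordan curve in $D(x,k-s-1)\setminus D(x,k)$ that separates $p_x$ from $\infty$. Put $h=k+\lceil\log_2\Lambda\rceil$.

Suppose $\gamma$ meets $U_{h+b}$. Then it meets $D(y,h+b)$ for one of boundedly many $y\in X_{h+b}$. We claim that $\gamma\not\subset D(y,h)$. Otherwise $p_x\in D(y,h)$, so $d(x,y)\le2^{-k}$ by (D2). Then $\gamma\subset D(y,h)\subset D(x,k)$ by (D1), which is false. So $\gamma$ crosses the ring $A(y,h)$. By \eqref{eq:ring} and (M1), the family of these curves has bounded modulus.

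The remaining curves lie in $D(x,k-s-1)\setminus U_{h+b}$, which has bounded area by (T4). It suffices to show that each has length at least $1/4$. A shorter curve $\gamma$ would lie in the open star of a vertex, and so would one of its two sides. Then $N(T)$ would contain $p_x$ or $\infty$ for some triangle $T$ meeting $\gamma$. But $|k_T-k|$ is bounded, by (T3) and (T4). So (T2) shows that $N(T)$ contains neither $p_x\in U_m$ nor $\infty$. This proves Step 2.

\emph{Step 3: quasisymmetry.} The two steps give $L_{k+s}\le L_k/2$ and $L_{k-1}\le l_{k-1-s}\le CL_k$. Hence there are constants $0<\alpha\le\beta$ with
\[
\frac{L_k}{l_{k'}}\le\frac{L_k}{L_{k'+s}}\le C\max\{2^{\alpha(k'-k)},2^{\beta(k'-k)}\},\qquad |k|,|k'|\le m/5 .
\]
Fix $m_0$, let $m$ be much larger, and let $y,z\ne x$ be points of $X_{m_0}\ni x$. Choose $k,k'$ with
\[
2^{-k}\le d(x,y)<2^{1-k},\qquad \Lambda2^{-k'}<d(x,z)\le2\Lambda2^{-k'} .
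\]
Then $p_y\in D(x,k)$, and $p_z\notin D(x,k')$ by (D2). So $|f_m(x)-f_m(y)|\le L_k$ and $|f_m(x)-f_m(z)|\ge l_{k'}$. Therefore $f_m$ is $\eta$-quasisymmetric on $X_{m_0}$, with $\eta(t)=C\max\{t^\alpha,t^\beta\}$ independent of $m_0$ and $m$.

Normalize the maps $f_m$ by similarities so that two fixed points of $\bigcup X_k$ go to $0$ and $1$. A subsequence converges at every point of the countable dense set $\bigcup X_k$. The limit is an $\eta$-quasisymmetric embedding, and it extends to $X$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A QS planar space is doubling, because subsets of $\C$ are. The other two conditions follow from Lemma \ref{lem:invariant} and Proposition \ref{prop:necessity}.

Conversely, assume the three conditions. We verify \eqref{eq:ring}. Choose an integer $c$ with $2^c\ge\Lambda2^{3a}+1$, and put $\eps=2^{-c-2a-3}$. Choose an even $b$ with $b/2\ge a+c$ and $2^{b/2}>\Lambda2^{2a}$. Let $m$ be large, $x\in X_m$ and $|k|\le m/2$, and put
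\[
j=k+b/2,\qquad n=m-c-4 .
\]
Take $u$ admissible in Definition \ref{def:cap} with $\sum_{\calB(\eps;j,n)}(\osc_Bu)^2\le C$. For each triangle define
\[
t(T)=\begin{cases}u(x_T),&k_T\ge j+c,\\0,&k_T<j+c.\end{cases}
\]
Give each vertex the value $t(T)$ of some triangle $T$ containing it, and extend linearly to a function $\psi$ on $\Sigma_m$.

If $N(T)$ meets $D(x,k+b)$, then (T3) gives $k_T\ge j+c$ and $d(x_T,x)<2^{-j}$, so $t(T)=1$. Thus $\psi=1$ on $D(x,k+b)$. If $N(T)\not\subset\inte D(x,k)$ and $k_T\ge j+c$, then (T2) and (D1) give $d(x_T,x)>2^{-k}$, so $t(T)=0$. Thus $\psi=0$ outside $\inte D(x,k)$. By (M1),
\begin{equation}\label{eq:energy}
\frac{2\pi}{\mu(A(x,k))}\le\int_{\Sigma_m}|\nabla\psi|^2\le C\sum_{T\cap T'\ne\emptyset}|t(T)-t(T')|^2 .
\end{equation}

Consider first the nonzero terms with $k_{T'}<j+c\le k_T$, or the reverse. Here $x_T\in B(x,2^{1-j})$, and $k_T\le j+c+2a$ by (T5). There are boundedly many such terms, and each is at most $1$.

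In every other nonzero term, $k_T,k_{T'}\ge j+c$ and $x_T\ne x_{T'}$. Put $i=\min\{k_T,m-4\}-c$, so that $j\le i\le n$. Choose $z\in X_i$ with $d(z,x_T)<2^{-i}$. By (T5), the ball $B=B(z,2^{1-i})$ contains both $x_T$ and $x_{T'}$. So the term is at most $(\osc_Bu)^2$.

We claim that $B\in\calB(\eps;j,n)$. This is clear if $i=n$. If $i<n$, then $i=k_T-c$, and $x_T$ is not $(2^{-i},\eps)$-interior by Lemma \ref{lem:exposed}. Also, $x_T$ and $x_{T'}$ are distinct points of $X_{k_T+2a}$, so $\diam B\ge2^{-k_T-2a}\ge\eps2^{-i}$. Hence $B$ is an $\eps$-hole ball.

Since $i+c\le k_T\le i+c+4$, each ball arises from boundedly many pairs $T,T'$. So the right side of \eqref{eq:energy} is bounded, and Proposition \ref{prop:ring} applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:continua}]
Part (1), and sufficiency in part (2), follow from Proposition \ref{prop:continua} and Theorem \ref{thm:main}. It remains to see that an $\eta$-quasisymmetric embedding $f$ into $\C$ has no necks. Take $C>1$ with $\eta(1/C)<1$. If $d(y,z)\ge Cr$, then $f(z)$ lies outside the smallest closed disk about $f(y)$ that contains $f(\overline B(y,r))$. The exterior of this disk is connected.
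\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:dim}]
If $\Cdim X<2$, then $X$ is doubling, and it has bounded transboundary capacity by Proposition \ref{prop:necessity}. So (1) follows from Theorem \ref{thm:main}.

For (2) it remains to show that a quasisymmetric image $Y\subset\C$ of $X$ has Assouad dimension less than $2$. Nagata dimension is quasisymmetrically invariant \cite[Theorem 1.2]{LS}, so that of $Y$ is at most $1$. Porous subsets of $\C$ have Assouad dimension less than $2$ \cite[Theorem 5.2]{Luu}. Suppose $Y$ is not porous. Then for each $\delta>0$ there is a closed disk, of some radius $R$, all of whose points are within $\delta R$ of $Y$. Take a cover of $Y$ as in the definition of Nagata dimension, with $s=4\delta R$, and replace each member by its open $2\delta R$-neighborhood. This gives an open cover of the disk with multiplicity at most $2$ and mesh at most $C\delta R$. For small $\delta$ this contradicts Lebesgue's covering theorem.
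\end{proof}

\section{Proof of Theorem \ref{thm:loewner}}\label{sec:loewner}

Let $X$ be as in Theorem \ref{thm:loewner}. By Heinonen and Koskela \cite[Theorems 3.13 and 5.12]{HK}, $X$ is an LLC continuum and supports a $(1,Q)$-Poincar\'e inequality. By Ahlfors regularity, this inequality says that there are $C$ and $\sigma\ge1$ such that every Lipschitz function $v$ and every ball $B$ satisfy
\begin{equation}\label{eq:PI}
\frac1{|B|}\int_B|v-v_B|\le C\Big(\int_{\sigma B}(\operatorname{Lip}v)^Q\Big)^{1/Q}.
\end{equation}
Here $v_B$ is the mean of $v$ over $B$, and $\operatorname{Lip}v$ is the pointwise Lipschitz constant.

By Proposition \ref{prop:continua}, $X$ is linearly planar. If $Q<2$, Theorem \ref{thm:dim} applies. So assume $Q\ge2$. We will verify \eqref{eq:ring}. The bound $Q\le2$ then follows from Tyson's theorem that quasisymmetric maps do not lower the Hausdorff dimension of a $Q$-regular $Q$-Loewner space \cite[Theorem 15.10]{Hei}.

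Constants may now also depend on $X$. Fix an integer $s$ with $2^s\ge32\Lambda$, put $C_0=\Lambda2^{2a+1}$, and let $c$ be a large constant.

\subsection{Averages}
Let $\theta$ be a Sobolev function on a part of $\Sigma_m$, and let $\theta_T$ be its mean over a triangle $T$. Vertex stars have boundedly many shapes, so they satisfy a uniform Poincar\'e inequality. Hence, if a connected set meets at most $M$ triangles, then any two of them satisfy
\begin{equation}\label{eq:chain}
|\theta_T-\theta_{T'}|\le C(M)\,\|\nabla\theta\|_{L^2},
\end{equation}
where the norm is taken over the union of the sets $N(\cdot)$ of those triangles.

For $w\in X_m$ choose a triangle $T_w$ containing $p_w$. Let $\{\chi_w\}$ be a $C2^m$-Lipschitz partition of unity on $X$ subordinate to the balls $B(w,2^{1-m})$, and put $v=\sum_w\theta_{T_w}\chi_w$ wherever this is defined. If $y\in X_m$, $j<m$, and $\theta$ is defined on $D(y,j-c)$, let
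\[
\theta(y,j)=v_{B(y,2^{-j})},\qquad e(y,j)=\|\nabla\theta\|_{L^2(D(y,j-c))} .
\]
We claim that for large $c$,
\begin{equation}\label{eq:avg}
|\theta(y,j)-\theta(y',j')|\le Ce(y,j)\quad\text{if } d(y,y')\le C_02^{-j},\ \ j\le j'\le j+s,\ \ j'<m .
\end{equation}
On $B(w,2^{-m})$ the function $v$ involves only points $w'$ with $p_{w'}\in D(w,m-1)$. By (T4), (T3) and \eqref{eq:chain}, we have $\operatorname{Lip}v\le C2^me_w$ there, where $e_w$ is the $L^2$ norm of $\nabla\theta$ on $D(w,m-1-a')$. Apply \eqref{eq:PI} to $B=B(y,(C_0+1)2^{-j})$. The left side of \eqref{eq:avg} is at most
\[
C\Big(\sum e_w^Q\Big)^{1/Q}\le C\Big(\sum e_w^2\Big)^{1/2},
\]
where we sum over the $w$ for which $B(w,2^{-m})$ meets $\sigma B$, and we have used $Q\ge2$. The corresponding disks have bounded overlap, and for large $c$ they lie in $D(y,j-c)$. This proves \eqref{eq:avg}.

\subsection{From a hole to the space}
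The next lemma is a trace estimate. It is proved by the standard method of averaging over a binary tree of paths.

\begin{lemma}\label{lem:trace}
Let $h<m$ satisfy $\Lambda2^{-h}<\diam X_m$. Let $z\in X_h$, and let $T$ be a triangle that contains a point of $\partial U_h\cap D(z,h)$. If $\theta$ is defined on $D(z,h-c)$, then $|\theta_T-\theta(z,h)|\le Ce(z,h)$.
\end{lemma}

\begin{proof}
A \emph{node} is a triple $(p,y,j)$ with $h\le j<m$, $y\in X_j$ and $p\in\partial U_j\cap D(y,j)$. We construct two children of each node with $j+s<m$.

Since $X$ is connected, so is $U_{j+s}$. Indeed, the balls $B(w,2^{-j-s})$, $w\in X_{j+s}$, cover $X$, and if those about $w$ and $w'$ meet, then $p_{w'}$ lies in both $D(w,j+s)$ and $D(w',j+s)$. Note that $p\notin U_{j+1}$. Let $H$ be the component of $\Sph\setminus U_{j+s}$ containing $p$. As a complementary component of a continuum, $H$ has connected boundary.

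Follow a path in $D(y,j)$ from $p$ to $p_y$, and stop at its first point $p_1$ in $U_{j+s}$. Then $p_1\in\partial H\cap D(y_1,j+s)$ for some $y_1\in X_{j+s}$. Put $D'=D(y_1,j+2)\subset U_{j+1}$.

If $\partial H\subset D'$, then the connected set $\Sph\setminus D'$, which contains $p$, lies in $H$. This is impossible: some $w\in X_m$ has $d(w,y_1)>\Lambda2^{-j-2}$, and then $p_w\in U_{j+s}\setminus D'$. Hence a subcontinuum of $\partial H\cap D'$ joins $p_1$ to a point $p_2\in\partial D'$. Choose $y_2\in X_{j+s}$ with $p_2\in D(y_2,j+s)$. The children are $(p_i,y_i,j+s)$, $i=1,2$. By (D1) and (D2),
\[
d(y_1,y_2)>2^{-j-2},\qquad d(y,y_i)\le2\Lambda2^{-j}.
\]

Choose a triangle $T_p\ni p$ for each node, and put $\Delta(p,y,j)=|\theta_{T_p}-\theta(y,j)|$. The point $p$ is joined to $p_i$ by a connected subset of $(D(y,j)\cup D')\setminus U_{j+s+1}$. By (T4), this set meets boundedly many triangles. So (T3), \eqref{eq:chain} and \eqref{eq:avg} give
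\[
\Delta(p,y,j)\le\Delta(p_i,y_i,j+s)+Ce(y,j),\qquad i=1,2 .
\]
If $j+s\ge m$, then $D(y,j)$ meets boundedly many triangles, and \eqref{eq:chain} gives $\Delta(p,y,j)\le Ce(y,j)$ directly.

Start from the node given in the statement, with $T_p=T$. The centers of all descendants of a node $(p,y,j)$ lie within $4\Lambda2^{-j}$ of $y$. As $2^s\ge32\Lambda$, the $2^i$ nodes at depth $i$ have distinct centers in $X_{h+is}$. So their disks $D(y,j-c)$ have bounded overlap, and all of them lie in $D(z,h-c)$. Averaging over the tree and using the Cauchy--Schwarz inequality, we obtain
\[
|\theta_T-\theta(z,h)|\le C\sum_i2^{-i}\sum_{\text{depth }i}e(y,j)\le C\sum_i2^{-i/2}e(z,h).\qedhere
\]
\end{proof}

\subsection{The ring estimate}
Choose an even $b$ with $b/2>a'$ and $2^{b/2}>\Lambda$. Let $m$ be large, $x\in X_m$ and $|k|\le m/2$. Map $A=A(x,k)$ conformally onto $\{1<|z|<e^\mu\}$, and let $\theta$ be the multivalued argument. Then $\int_A|\nabla\theta|^2=2\pi\mu$, and $\theta$ has no single-valued branch on the curve $\gamma=\partial D(x,k+b/2)$. Put $h=k+b+c+1$.

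Cover $\gamma$ by the disks $D(y,h)$, $y\in X_h$, that meet it, and by the triangles that meet $\gamma\setminus U_h$. By (D2) and (T4), this cover has boundedly many members. For a triangle $T$ of the cover, (T3) gives $N(T)\subset A$. For a disk of the cover, (D1) and (D2) give
\[
2^{-k-b/2}<d(x,y)\le\Lambda2^{-k-b/2}.
\]
Hence the larger disk $V_y=D(y,h-c-1)$ lies in $A$. Moreover $\Lambda2^{-h}<\diam X_m$, so Lemma \ref{lem:trace} is available whenever the cover contains a disk.

Each branch of $\theta$ on a member of the cover has a \emph{value}. For a triangle it is $\theta_T$. For a disk it is $\theta(y,h)$, computed with the extension of the branch to $V_y$.

If two members intersect, they lie in a common simply connected subset of $A$, namely a vertex star or a disk $V_y$. So a branch on one continues to a unique branch on the other. We claim that the two values differ by at most $C\sqrt\mu$.
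\begin{itemize}
\item For two triangles this is \eqref{eq:chain}.
\item For two disks it is \eqref{eq:avg}.
\item Suppose a triangle $T$ of the cover meets $D(y,h)$. Since $T\not\subset U_h$, it contains a point of $\partial U_h\cap D(z,h)$ for some $z\in X_h$. By (T3), $d(y,z)\le C_02^{-h}$, so $D(z,h-c)\subset V_y$. The claim follows from Lemma \ref{lem:trace} and \eqref{eq:avg}.
\end{itemize}

Since $\theta$ has no branch on $\gamma$, there is a cycle of distinct members, with consecutive ones intersecting, along which continuation changes the branch by a nonzero multiple of $2\pi$. The length of this cycle is bounded. Therefore $2\pi\le C\sqrt\mu$, which is \eqref{eq:ring}. By Proposition \ref{prop:ring}, $X$ is QS planar. \qed

\end{document}
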